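\documentclass[11pt]{article}
\usepackage{amsmath,amssymb,amsthm,bm,mathrsfs}
\usepackage[margin=1.1in]{geometry}
\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{pro}[thm]{Proposition}
\theoremstyle{definition}
\newtheorem{defin}[thm]{Definition}
\newtheorem{rem}[thm]{Remark}
\newcommand{\RR}{{\mathbb R}}
\newcommand{\HH}{{\mathbb H}}
\newcommand{\EE}{{\mathbb E}}
\newcommand{\PP}{{\mathbb P}}
\newcommand{\X}{{\mathbf X}}
\newcommand{\B}{{\mathbf B}}
\newcommand{\Q}{{\mathcal Q}}
\newcommand{\Ca}{{\mathscr C}^{\alpha}}
\newcommand{\ep}{\varepsilon}
\newcommand{\id}{{\rm id}}
\numberwithin{equation}{section}

\begin{document}
\title{Almost sure uniqueness for reflected rough differential equations with degenerate coefficients}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We prove that a rough differential equation without drift, reflected normally or obliquely at the boundary of a smooth bounded domain in $\RR^d$, is well posed for almost every path of a fractional Brownian motion with Hurst parameter $1/4<H\le 1/2$. The coefficient is an arbitrary smooth function, which may be tangent to the boundary or vanish there. Uniqueness holds for all starting points at once and among all solutions, adapted or not. The solution is H\"older continuous, with any exponent below one, in the starting point and in the driving rough path. A drift is allowed if it lies in the range of the coefficient near the boundary; by an example of Gassiat, a general drift is not. The proof rests on reflection positivity and applies to every reversible rough path with H\"older exponent above $1/4$. We also show that the exceptional null set has to depend on the coefficient.

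{\it Keywords:}\, reflected rough differential equation, fractional Brownian motion, path-by-path uniqueness, reflection positivity
\end{abstract}

\section{Introduction}

In \cite{aida}, Aida gave a meaning to the equation
\begin{equation}\label{intro}
dY_t=\sigma(Y_t)\,d\X_t+d\Phi(t),\qquad Y_t\in\bar D,
\end{equation}
where $\X$ is a $p$-rough path with $2\le p<3$ and $\Phi$ is the reflection term which keeps $Y$ in a domain $D\subset\RR^d$. He proved that a solution exists; see \cite{aida2} for weaker assumptions on $D$. He left two questions open: is the solution unique, and does it depend continuously on $\X$? Without these properties, the theory of reflected diffusions \cite{lions-sznitman} has no counterpart for a noise such as fractional Brownian motion with $H<1/2$.

Uniqueness has since been proved for $p<2$ in orthants by Falkowski and S{\l}omi\'nski \cite{fs}, for $d=1$ by Deya, Gubinelli, Hofmanov\'a and Tindel \cite{dght}, for coefficients of a special form \cite{alp}, and for additive noise \cite{cmr,gm}. On the other hand, Gassiat \cite{gassiat} showed that it fails in a half-plane for every $p>2$. It even fails almost surely for an equation with a constant drift driven by a fractional Brownian motion with $H<1/2$. In his example the coefficient vanishes at the starting point, and he conjectured that uniqueness could be restored by Brownian regularity of the signal or by non-degeneracy of the coefficient.

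We show that neither is needed for (\ref{intro}) itself, which has no drift. Let $D$ be smooth and bounded, let $\sigma$ be any smooth function, and let $\X$ be the canonical lift of a fractional Brownian motion with $1/4<H\le1/2$. We prove (Theorem~\ref{fbm theorem}) that, almost surely, (\ref{intro}) has exactly one solution from every point and a H\"older continuity theorem holds at $\X$. In particular, the Wong--Zakai approximations converge. We impose no ellipticity, transversality or bracket condition, and the reflection may be oblique. A drift of the form $\sigma u$ near the boundary can be added, so equations which are elliptic on the boundary are a special case. Two restrictions cannot be removed: a general drift is excluded by \cite{gassiat}, and the null set must depend on $\sigma$ (Theorem~\ref{counterexample}). We do not treat the non-smooth domains of \cite{aida}.

The mechanism is the following. Let $\alpha$ be the H\"older exponent of the signal. An excursion of duration $\ell$ from the boundary multiplies the distance between two nearby solutions by $1+O(\ell^{2\alpha})$, up to first order terms which cancel. So one expects uniqueness if $\alpha>1/4$ and one solution touches the boundary in only about $\ell^{-1/2}$ intervals of length $\ell$. For a symmetric random walk, this count goes back to Sparre Andersen \cite[Chapter XII]{feller}. We show that it holds, up to a logarithm, for an Euler approximation of (\ref{intro}), however degenerate $\sigma$ is. The reason is that fractional Brownian motion with $H\le1/2$ is reflection positive \cite{jno}: given a hidden state, its past and its future are independent and have the same law. The squared norm of an operator which counts excursions then becomes an expectation over two-sided paths, which we count by splitting them at their minimum. This splitting underlies the Wiener--Hopf factorization of Markov additive processes \cite{arjas-speed}, and related time reversal arguments are used for persistence probabilities in \cite{ddg,agp}. The new difficulty is that the reflection changes the subsequent motion, so the height above the boundary is not a function of an additive functional. Our deduction of uniqueness, by comparing an arbitrary solution with a dense family of well-behaved approximations, is in the spirit of \cite{davie,shaposhnikov}.

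Section 2 fixes the notion of solution and reduces the problem to a half-space. Section 3 contains a deterministic stability estimate for solutions with sparse contact times. In Section 4 we define reversible rough paths, count the contact times, and prove uniqueness and continuity. Section 5 treats fractional Brownian motion and the drift. In Section 6 we show that the null set depends on the coefficient.

\section{Preliminary}

Throughout, $d\ge2$, $T>0$ and $1/4<\alpha<1/2$. We write $y=(y^1,y')\in\RR\times\RR^{d-1}$ and $\HH=\{y^1>0\}$. For a path $w$, we put $w_{s,t}=w_t-w_s$ and denote by $\|w\|_I$ its total variation on an interval $I$. The constants $C,c>0$ may change from line to line.

Let $\Ca$ be the space of geometric $\alpha$-H\"older rough paths over $\RR^n$ on $[0,T]$, that is, the closure of the lifts of piecewise linear paths for the distance
\[
\varrho_\alpha(\X,\bar\X)=\max_{i=1,2,3}\ \sup_{s<t}\frac{|X^i_{s,t}-\bar X^i_{s,t}|}{|t-s|^{i\alpha}}.
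\]
Let $\sigma$ be smooth with compact support. The equation $dy=\sigma(y)d\X$ defines a flow of diffeomorphisms $\varphi_{s,t}$ from time $s$ to time $t$, and $\varphi_{t,s}=\varphi_{s,t}^{-1}$ is the flow driven by the time reversal of $\X$. For $\X,\bar\X$ in a bounded subset of $\Ca$ and all $s,t$,
\begin{equation}\label{flow}
\|\varphi_{s,t}-\id\|_{C^2}\le C|t-s|^\alpha,\qquad
\|\varphi_{s,t}-\bar\varphi_{s,t}\|_{C^1}\le C\varrho_\alpha(\X,\bar\X)|t-s|^\alpha .
\end{equation}
See \cite[Chapters 10, 11]{fv}.

We study the equation
\begin{equation}\label{rrde}
dY_t=\sigma(Y_t)\,d\X_t+b(Y_t)\,dt+\gamma(Y_t)\,dK_t
\end{equation}
with smooth, compactly supported $\sigma$ and $b$, under one of the following conditions.
\begin{enumerate}
\item[(S)] $D$ is a bounded domain with smooth boundary, and $\gamma$ is a smooth vector field with $(\gamma,\bm n)>0$ on $\partial D$, where $\bm n$ is the inward unit normal.
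\item[(F)] $D=\HH$ and $\gamma=e_1$.
\end{enumerate}
Under (S), the assumption of compact support is no restriction.

\begin{defin}\label{solution}
A solution to (\ref{rrde}) on $[s,t]$ is a pair $(Y,K)$ of continuous paths with the following properties.
\begin{enumerate}
\item[(1)] $Y_r\in\bar D$, $K$ is non-decreasing, $K_s=0$ and $\int_s^t1_D(Y_r)\,dK_r=0$.
\item[(2)] Let $\Phi=\int_s^\cdot b(Y_r)dr+\int_s^\cdot\gamma(Y_r)dK_r$. Then $Y$ solves the rough differential equation $dY=\sigma(Y)d\X+d\Phi$ driven by the joint lift of $\X$ and the bounded variation path $\Phi$.
\end{enumerate}
\end{defin}

For $b=0$ and $\gamma=\bm n$ this is the definition in \cite{aida}. Condition (2) is equivalent to
\begin{equation}\label{lagrange}
\varphi_{r,s}(Y_r)=Y_s+\int_s^rD\varphi_{r',s}(Y_{r'})\,d\Phi_{r'},\qquad s\le r\le t.
\end{equation}
Indeed, for a piecewise linear driver, (\ref{lagrange}) follows from (2) by the chain rule, and it extends to $\Ca$ by Lyons' continuity theorem. Conversely, for given $\Phi$, (\ref{lagrange}) is a Stieltjes equation for $\varphi_{r,s}(Y_r)$ with a Lipschitz coefficient, so it has only one solution. This flow decomposition is standard; see for instance \cite{rs}.

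Formula (\ref{lagrange}) is invariant under changes of coordinates, and on short time intervals it involves the coefficients only near the trajectory. This reduces (S) to (F). If $\iota$ is a local parametrization of $\partial D$, the inverse of $(r,x)\mapsto\exp(r\gamma)(\iota(x))$ is a chart which maps $D$ locally to $\HH$ and $\gamma$ to $e_1$. We cover $\partial D$ by finitely many such charts. After shrinking them, we extend the transported coefficients to compactly supported ones on $\RR^d$. If $b=\sigma u$ near $\partial D$ with $u$ smooth, we extend $\sigma$ and $u$ separately, so that $b=\sigma u$ everywhere in each flat problem. As long as a solution stays in a chart, its image solves the flat problem with the same $K$. We fix $r_0>0$ such that each ball $B(y,3r_0)$, $y\in\bar D$, lies in $D$ or in one chart.

\begin{lem}\label{apriori}
Assume {\rm (S)} or {\rm (F)}.
\begin{enumerate}
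\item[$(1)$] For $\X$ in a bounded subset of $\Ca$, there is a constant $C$ such that every solution satisfies $|Y_{s,t}|+K_{s,t}\le C|t-s|^\alpha$.
\item[$(2)$] For every $\X\in\Ca$, $s\in[0,T]$ and $y\in\bar D$, there is a solution on $[s,T]$ with $Y_s=y$.
\end{enumerate}
\end{lem}

\begin{proof}
(1) Assume (F). We may suppose that $t-s$ is so small that $\|D\varphi_{r,s}-I\|_\infty\le1/2$ for $r\in[s,t]$. If $K_{s,t}>0$, let $r$ be the last time in $[s,t]$ with $Y^1_r=0$. Then $K_{s,r}=K_{s,t}$, and (\ref{lagrange}) and (\ref{flow}) give
\[
\tfrac12K_{s,t}-C(t-s)\le\varphi_{r,s}(Y_r)^1\le C(t-s)^\alpha .
\]
The bound on $Y_{s,t}$ now follows from (\ref{lagrange}). Under (S), the estimate holds as long as $Y$ stays in one of the balls $B(y,3r_0)$. Hence the time $Y$ needs to travel the distance $r_0$ is bounded below, and (1) follows.

(2) For a piecewise linear driver, a unique solution is obtained in each chart by Picard iteration, since the one-dimensional Skorohod map is Lipschitz for the supremum norm. Approximate $\X$ by such drivers. By (1) the solutions have a uniformly convergent subsequence. Definition~\ref{solution}\,(1) and (\ref{lagrange}) pass to the limit by (\ref{flow}).
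\end{proof}

\section{Reflected differential equations with sparse contact times}

Nothing in this section is random. We assume (F) and fix $\X\in\Ca$. Let $[a,a']$ be an interval of length at most $1$ on which $\|D\varphi_{s,t}-I\|_\infty\le1/20$ for all $s,t$. Put
\[
\rho_t(w)=\varphi_{a,t}(w)^1,\qquad v_t(w)=D\varphi_{a,t}(w)^{-1}e_1,\qquad
\hat b_t(w)=D\varphi_{a,t}(w)^{-1}b(\varphi_{a,t}(w)).
\]
By (\ref{flow}), the functions $\nabla\rho_t,v_t,\hat b_t$ are bounded, Lipschitz in $w$ and $\alpha$-H\"older in $t$. If $(Y,K)$ is a solution, then $W_t=\varphi_{t,a}(Y_t)$ satisfies $dW=v_t(W)dK+\hat b_t(W)dt$ and $Y^1_t=\rho_t(W_t)$. We allow errors in both relations.

\begin{defin}\label{approximate}
Let $h=2^{-m}$, $\ep\ge h^\alpha$ and $M\ge1$. A triple $(W,K,q)$ of continuous paths on $[a,a']$ is an \emph{$(\ep,h)$-solution} with constant $M$ if $K$ is non-decreasing, $K_a=0$, $q\ge0$, $\int q\,dK=0$, $|W_{s,t}|+K_{s,t}\le M|t-s|^\alpha$, and the errors
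\[
R_t=W_{a,t}-\int_a^tv_r(W_r)\,dK_r-\int_a^t\hat b_r(W_r)\,dr,\qquad e_t=q_t-\rho_t(W_t)
\]
satisfy $\|R\|_{[a,a']}\le M\ep$, $|e_a|\le M\ep$ and $|e_{s,t}|\le M\ep(|t-s|\vee h)^\alpha$.

It is \emph{$\Lambda$-sparse} if, for each $\ell=2^{-i}\in[h,1]$, the path $K$ increases on at most $\Lambda\ell^{-1/2}$ of the intervals $a+[(k-1)\ell,k\ell]$.
\end{defin}

The main result of this section requires sparseness of only one of two solutions.

\begin{pro}\label{stability}
There are $C,h_0>0$, depending only on $\alpha,d,M,b$ and the constant in $(\ref{flow})$, with the following property. Let $h\le h_0$ and $\Lambda\ge2$. If $(W,K,q)$ and $(\tilde W,\tilde K,\tilde q)$ are $(\ep,h)$-solutions with constant $M$ and the second is $\Lambda$-sparse, then
\[
\sup_{[a,a']}\bigl(|W-\tilde W|+|K-\tilde K|\bigr)\le
\exp\bigl(C\Lambda^{2-4\alpha}\log\Lambda\bigr)\bigl(|W_a-\tilde W_a|+\ep\bigr).
\]
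\end{pro}

We shall use the elementary bound
\begin{equation}\label{sum}
\sum_{\ell=2^{-i}\le1}\min\bigl(\ell^{-1},\Lambda\ell^{-1/2}\bigr)\,\ell^{2\alpha}\le C\Lambda^{2-4\alpha},\qquad\Lambda\ge1,
\end{equation}
which holds for $1/4<\alpha<1/2$ by splitting the sum at $\ell=\Lambda^{-2}$.

\begin{proof}[Proof of Proposition~$\ref{stability}$]
Take $a=0$. Put $Z=W-\tilde W$, $L=K-\tilde K$, $\xi=q-\tilde q$, $v_t=v_t(W_t)$ and $g_t=\int_0^1\nabla\rho_t(\tilde W_t+\lambda Z_t)d\lambda$. Then
\begin{equation}\label{linear}
dZ=v\,dL+dP,\qquad \xi=(g,Z)+e-\tilde e,
\end{equation}
where
\[
dP=\bigl(v_t(W_t)-v_t(\tilde W_t)\bigr)d\tilde K+\bigl(\hat b_t(W_t)-\hat b_t(\tilde W_t)\bigr)dt+dR-d\tilde R.
\]
The paths $v,g$ are $\alpha$-H\"older with constant $C$. They stay within $1/20$ of $e_1$, so $|(g_t,v_t)-1|\le1/8$. We extend all paths as constants on $[a',1]$.

Below, all intervals are dyadic and of length at least $h$. For $I=[s,t]$, put
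\[
\lambda(I)=\max_{r,r'\in I}|L_{r,r'}|,\qquad E(I)=\max_{r\in I}\Bigl|\int_s^rv_{s,r'}\,dL_{r'}\Bigr| .
\]
Fix an interval $J$ with left end point $s_0$, and let $\delta=\sup_J|Z|+\ep$. Then
\begin{equation}\label{P}
\|P\|_J\le C\delta|J|^\alpha+C\ep,\qquad|\xi_{s_0}|\le C(|Z_{s_0}|+\ep).
\end{equation}

\emph{Step 1.} Let $I=[s,t]\subset J$ and $r\in I$. By (\ref{linear}),
\begin{equation}\label{Z}
|Z_{s,r}-v_sL_{s,r}|\le E(I)+\|P\|_I,
\end{equation}
and $\xi_{s,r}=(g_s,Z_{s,r})+(g_{s,r},Z_r)+(e-\tilde e)_{s,r}$. Hence $x_r=\xi_s+L_{s,r}$ satisfies
\[
|x_r-\xi_r|\le\nu:=\tfrac18\lambda(I)+C\bigl(E(I)+\|P\|_I+\delta|I|^\alpha\bigr).
\]
Where $x>\nu$ we have $q>0$, so $K$ is locally constant and $x$ is locally non-increasing. Likewise $x$ is locally non-decreasing where $x<-\nu$. Thus $x$ is the sum of a path with values in $[-\nu,\nu]$ and a path of constant sign whose modulus $(|x|-\nu)^+$ is non-increasing. Therefore
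\[
\lambda(I)\le2\nu+(|x_s|-\nu)^+-(|x_t|-\nu)^+\le|\xi_s|-|\xi_t|+4\nu,
\]
and so
\begin{equation}\label{telescope}
\lambda(I)\le2(|\xi_s|-|\xi_t|)+C\bigl(E(I)+\|P\|_I+\delta|I|^\alpha\bigr).
\end{equation}

\emph{Step 2.} Call $I$ \emph{active} if $\tilde K$ is not constant on $I$. Put
\[
G(J)=\sum_{I\subset J\text{ active}}|I|^{2\alpha},\qquad\eta(J)=|J|^\alpha+G(J).
\]
Let $\mathcal P_0=\{J\}$, and obtain the partition $\mathcal P_{i+1}$ from $\mathcal P_i$ by halving every active interval longer than $h$. Let $\mathcal T$ be the set of all intervals which occur, and $\mathcal T_i$ the set of those of length $2^{-i}|J|$. Then $\mathcal T_i\subset\mathcal P_i\subset\bigcup_{j\le i}\mathcal T_j$ and $\sum_{\mathcal T}|I|^{2\alpha}\le2\eta(J)$. Put $S=\sum_{\mathcal T}|I|^\alpha\lambda(I)$.

If $I$ has halves $I_1,I_2$, then $E(I)\le E(I_1)+E(I_2)+C|I|^\alpha\lambda(I)$. If $I$ is not active, then $L$ is monotone on $I$ and $E(I)\le C|I|^\alpha\lambda(I)$. If $|I|=h$, then $E(I)\le Ch^\alpha(\|K\|_I+\|\tilde K\|_I)$. Since $h^\alpha\le\delta$, these three bounds give, for every $i$,
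\begin{equation}\label{E}
\sum_{I\in\mathcal P_i}E(I)\le C(S+\delta|J|^\alpha).
\end{equation}
Sum (\ref{telescope}) over $\mathcal P_i$. The first term telescopes, and (\ref{P}) and (\ref{E}) yield
\begin{equation}\label{level}
\sum_{I\in\mathcal T_i}\lambda(I)\le C\Bigl(|Z_{s_0}|+\ep+S+\delta\sum_{j\le i}\sum_{I\in\mathcal T_j}|I|^\alpha\Bigr).
\end{equation}
Multiplying by $(2^{-i}|J|)^\alpha$ and summing over $i$, we get $S\le C|J|^\alpha S+C\delta\eta(J)$. If $\eta(J)$ is small, this gives $S\le C\delta\eta(J)$. Now (\ref{level}) and (\ref{E}) for $i=0$, together with (\ref{Z}) and (\ref{P}), show that
\[
\delta+\lambda(J)\le C(|Z_{s_0}|+\ep)+C\delta\eta(J).
\]
Hence there is $c_0>0$ such that
\begin{equation}\label{local}
\eta(J)\le c_0\quad\Longrightarrow\quad\sup_J|Z|+\ep+\lambda(J)\le C(|Z_{s_0}|+\ep).
\end{equation}

\emph{Step 3.} Choose $h_0$ with $2h_0^\alpha\le c_0$, so that $\eta(J)\le c_0$ whenever $|J|=h$. Sparseness gives $G(J)\le C\Lambda|J|^{2\alpha-1/2}$. Thus the intervals with $\eta(J)>c_0$ have at most $C\log\Lambda$ different lengths. By (\ref{sum}), $G([0,1])\le C\Lambda^{2-4\alpha}$. Since $G$ is superadditive, there are at most $C\Lambda^{2-4\alpha}$ such intervals of each length. Therefore the maximal intervals with $\eta(J)\le c_0$ form a partition of $[0,1]$ with at most $C\Lambda^{2-4\alpha}\log\Lambda$ members. We conclude by applying (\ref{local}) to them in turn.
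\end{proof}

\section{Reflected differential equations driven by reversible rough paths}

Let $\X=(\X_{s,t})_{s,t\in\RR}$ be a random geometric rough path on the whole line, with $\X_{t,s}=\X_{s,t}^{-1}$. All times in the next definition are dyadic rationals.

\begin{defin}\label{reversible}
$\X$ is \emph{reversible} if there is a process $(U_t)$ with values in a standard Borel space such that the following hold.
\begin{enumerate}
\item[(R1)] The family $(U_t,\X_{s,t})_{s,t}$ has the same law as $(U_{t+r},\X_{s+r,t+r})_{s,t}$ for every $r$, and the same law as $(U_{-t},\X_{-s,-t})_{s,t}$.
\item[(R2)] Given $U_0$, the families $(U_t,\X_{0,t})_{t\ge0}$ and $(U_t,\X_{0,t})_{t\le0}$ are independent.
\end{enumerate}
\end{defin}

\begin{thm}\label{main theorem}
Let $1/4<\alpha<\beta<1/2$, and let $\X$ be a reversible rough path which is almost surely locally $\beta$-H\"older. Assume {\rm (S)}, and assume that $b=0$ near $\partial D$. Then the following hold almost surely.
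\begin{enumerate}
\item[$(1)$] For every $s\in[0,T]$ and $y\in\bar D$, equation $(\ref{rrde})$ has exactly one solution on $[s,T]$ with $Y_s=y$.
\item[$(2)$] For every $\theta\in(0,1)$ there is a finite random constant $C$ with the following property. Let $s\in[0,T]$ and $\bar\X\in\Ca$ with $\varrho_\alpha(\X,\bar\X)\le1$. Then any solutions $(Y,K)$ and $(\bar Y,\bar K)$ on $[s,T]$, driven by $\X$ and $\bar\X$ respectively, satisfy
\begin{equation}\label{continuity}
\sup_{[s,T]}\bigl(|Y-\bar Y|+|K-\bar K|\bigr)\le C\bigl(|Y_s-\bar Y_s|+\varrho_\alpha(\X,\bar\X)\bigr)^\theta .
\end{equation}
\end{enumerate}
\end{thm}

The proof compares all solutions with an Euler approximation. Until the last step we work in one chart, so we assume (F) and $b=0$. Let $\Q\subset\RR^{d-1}$ be an open ball such that $\RR\times\Q$ contains the support of $\sigma$ and the image of the chart.

Let $N=2^m$, $m\ge1$, and $h=1/N$. To break ties, we take independent random variables $\zeta_k$, $k\in\mathbb Z$, uniform on $[0,h]$ and independent of $(U,\X)$. Put
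\[
\Theta_k=(U_{kh},\zeta_k),\qquad\psi_{j,k}(y)=\varphi_{jh,kh}(y+\zeta_je_1)-\zeta_ke_1 .
\]
The maps $\psi_{j,k}$ form a flow which preserves $\RR\times\Q$, and $(\Theta,\psi)$ inherits (R1) and (R2) in integer time.

Let $\Pi(y)=(y^1\vee0,y')$. The \emph{scheme started from $(j,x)$}, where $x\in\RR^{d-1}$, runs in both directions of time. It is defined by $y_j=(0,x)$ and
\begin{equation}\label{scheme}
y_{k\pm1}=\Pi\psi_{k,k\pm1}(y_k)=\psi_{k,k\pm1}(y_k)+\kappa_{k\pm1}e_1,
\end{equation}
with the upper sign for $k\ge j$ and the lower sign for $k\le j$. We call $k\ne j$ a \emph{contact time} if $\kappa_k>0$, and we put $F_{j,k}(x)=y_k'$. An interval of integers is \emph{regular} if $\|D\psi_{i,r}-I\|_\infty\le1/2$ for all $i,r$ in it.

\begin{lem}\label{geometry}
Let $[j,k]$ be regular. Then the following statements hold, as do their analogues with time reversed.
\begin{enumerate}
\item[$(1)$] The scheme started from $(j,x)$ satisfies
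\[
\psi_{r,i}(y_r)^1\ge y_i^1+\tfrac12(\kappa_{i+1}+\dots+\kappa_r),\qquad j\le i<r\le k.
\]
\item[$(2)$] For $j\le r\le k$, the set $\Sigma_{j,r}=\{y:\min_{j\le i\le r}\psi_{r,i}(y)^1=0\}$ is the graph of a Lipschitz function of $y'$. For $r<k$, the map $\Pi\psi_{r,r+1}$ is a bi-Lipschitz bijection from $\Sigma_{j,r}$ onto $\Sigma_{j,r+1}$. In particular $F_{j,k}$ is a bi-Lipschitz homeomorphism of $\Q$.
\end{enumerate}
\end{lem}

\begin{proof}
We have $\partial_1\psi^1_{r,i}\ge1/2$. Hence $\psi_{r+1,i}(y_{r+1})^1\ge\psi_{r,i}(y_r)^1+\frac12\kappa_{r+1}$, which gives (1). A minimum of finitely many functions $\psi^1_{r,i}$ is Lipschitz and increases in $y^1$ at rate at least $1/2$, so its zero set is a Lipschitz graph. In particular
\[
\psi_{r,r+1}(\Sigma_{j,r})=\{y:\min_{j\le i\le r}\psi_{r+1,i}(y)^1=0\}
\]
is the graph of a Lipschitz function $f$. The set $\Sigma_{j,r+1}$ is the graph of $f\vee0$, and $\Pi$ maps the first graph onto the second without changing $y'$.
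\end{proof}

Let $J_{j,k}=|\det DF_{j,k}|$, with the value $0$ where $F_{j,k}$ is not differentiable. For an integer $0\le\ell<N$, define the survival sets
\[
S^\pm_\ell(j)=\{x\in\Q:\psi_{j,j\pm i}(0,x)^1>0\text{ for }1\le i\le\ell\}.
\]
For $k\ne j$, let $\pm$ be the sign of $k-j$. Let $C^\ell_{j,k}$ be the set of $x\in S^\pm_\ell(j)$ such that $k$ is a contact time of the scheme started from $(j,x)$. We declare it empty if the interval between $j$ and $k$ is not regular. It is also empty when $|k-j|\le\ell$, so it depends only on the flow between $j$ and $k$. By Lemma~\ref{geometry}\,(2),
\[
V^\ell_{j,k}f=1_{C^\ell_{j,k}}\,J_{j,k}^{1/2}\,f\circ F_{j,k}
\]
defines a random contraction of $L^2(\Q)$. Let $\mathcal H$ be the Hilbert space of square integrable $L^2(\Q)$-valued functions of $\Theta_0$. We define an operator on $\mathcal H$ by
\[
(A_\ell f)(\Theta_0)=\sum_{k=1}^N\EE\bigl[V^\ell_{0,k}f(\Theta_k)\,\big|\,\Theta_0\bigr].
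\]
It describes a first excursion longer than $\ell$, followed by a contact at some later time. The next lemma is the core of the paper.

\begin{lem}\label{operator}
For $0\le\ell<N$ we have $\|A_\ell\|^2\le3N/(\ell+1)$.
\end{lem}

\begin{proof}
We drop the index $\ell$. Since $A$ preserves positivity, it suffices to bound $\|A^*f\|$ for $f\ge0$. By (R1),
\[
\pi(\Theta_0,x):=\PP(x\in S^+(0)\,|\,\Theta_0)=\PP(x\in S^-(0)\,|\,\Theta_0).
\]
Every function in the range of $A$ vanishes where $\pi=0$. So we may assume that $f=\pi\phi$ with $\phi\ge0$. All integrands below are non-negative.

Put $\hat C_{j,k}=C_{j,k}\cap S^+(j)\cap S^-(j)$ and
\[
\Gamma_{j,k}=1_{F_{j,k}(\hat C_{j,k})}\cdot\bigl(\phi(\Theta_j,\cdot)\,J_{j,k}^{-1/2}\bigr)\circ F_{j,k}^{-1}.
\]
By stationarity, $A^*f(\Theta_0)=\sum_k\EE[V_{-k,0}^*f(\Theta_{-k})\,|\,\Theta_0]$. By (R2) at time $-k$, the factor $\pi(\Theta_{-k},\cdot)$ of $f$ may be replaced in this expectation by the indicator of $S^-(-k)$. This gives the first of the identities
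\[
A^*f(\Theta_0)=\sum_{k=1}^N\EE[\Gamma_{-k,0}\,|\,\Theta_0]=\sum_{k=1}^N\EE[\Gamma_{k,0}\,|\,\Theta_0],
\]
and the second follows by time reversal. The function $\Gamma_{-k,0}$ depends on the past of time $0$, and $\Gamma_{k,0}$ on its future. Hence (R2) gives
\[
\|A^*f\|^2=\sum_{k,k'=1}^N\EE\int_\Q\Gamma_{-k,0}\,\Gamma_{k',0}
\le\sum_{k,k'=1}^N\EE\int_\Q\Gamma_{-k,0}^2\,1_{F_{k',0}(\hat C_{k',0})}.
\]
For the inequality, we applied $2ab\le a^2+b^2$ on the intersection of the two sets in the indicators. The two resulting sums are equal by time reversal. Now shift time by $k$ and change variables by $F_{0,k}$. The Jacobians cancel, and we obtain
\begin{equation}\label{schur}
\|A^*f\|^2\le\EE\int_\Q\phi(\Theta_0,x)^2\,\#\mathcal M(x)\,dx .
\end{equation}
Here $\mathcal M(x)$ is the set of pairs $(k,r)$ with $1\le k\le N$ and $1\le r-k\le N$ such that
\[
x\in\hat C_{0,k}\quad\text{and}\quad F_{0,k}(x)=F_{r,k}(z)\ \text{ for some }z\in\hat C_{r,k}.
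\]

We bound $\#\mathcal M(x)$ for each fixed realization. Let $(y_i)$ be the scheme started from $(0,x)$, and let $(k,r)\in\mathcal M(x)$. The scheme started from $(r,z)$ has a contact at time $k$, at the same point $y_k$. The time reversal of Lemma~\ref{geometry}\,(1) gives $\psi_{k,i}(y_k)^1>0$ for $k<i\le r$. Thus $k$ is the last contact time of $(y_i)$ in $[1,r]$. In particular, $r$ determines $k$.

Suppose that $(k_1,r_1),(k_2,r_2)\in\mathcal M(x)$, with corresponding points $z_1,z_2$, and that $r_1<r_2\le r_1+\ell$. Since $r_2-k_2>\ell$, we have $k_2<r_1$. Hence $k_1=k_2=:k$. Consider the two backward schemes at time $r_1$. The first is at $p_1=(0,z_1)$. As $z_2\in S^-(r_2)$, the second is at $p_2=\psi_{r_2,r_1}(0,z_2)$, and $p_2^1>0$. In particular $p_1\ne p_2$. Since $z_1\in S^+(r_1)$ and $z_2\in S^-(r_2)$, both points belong to
\[
\{y:\min_{r_1\le i\le r_2}\psi_{r_1,i}(y)^1=0\}.
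\]
The interval $[k,r_2]$ is regular. By the time reversal of Lemma~\ref{geometry}\,(2), the backward steps from $r_1$ to $k$ are injective on this set. But they send both $p_1$ and $p_2$ to $y_k$, which is a contradiction.

The admissible values of $r$ therefore lie in $[2,2N]$ and differ by at least $\ell+1$. So $\#\mathcal M(x)\le3N/(\ell+1)$. Finally, $\mathcal M(x)$ is empty unless $x\in S^+(0)\cap S^-(0)$. Given $\Theta_0$, this event has probability $\pi(\Theta_0,x)^2$ by (R2). Since $f=\pi\phi$, (\ref{schur}) proves the lemma.
\end{proof}

We turn this bound into an exponential moment, as in Kac's moment formula. Consider the scheme started from $(j,x)$. Let $c_0=j$, and let $c_1<c_2<\cdots$ be its contact times after $j$. Let $\mathcal N_\ell(k)$ be the number of $i\ge0$ with $c_{i+1}\le k$ and $y'_{c_i}\in S^+_\ell(c_i)$. Put $\eta_\ell=\frac12\sqrt{(\ell+1)/(3N)}$ and
\[
\mathcal Z_j(x)=\sum_{\ell=0}^{N-1}\sum_{k=j+1}^{j+N}1_{C^0_{j,k}}(x)\,J_{j,k}(x)^{1/2}\,(1+\eta_\ell)^{\mathcal N_\ell(k)} .
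\]
We call $(j,x)$ \emph{good} if $\mathcal Z_j(x)\le N^{2d+4}$ and there is no tie, that is, $\psi_{k-1,k}(y_{k-1})^1\ne0$ for $j<k\le j+N$. This property depends only on the flow $\psi$ on $[j,j+N]$.

\begin{lem}\label{good}
There is a deterministic constant $C$ such that, for all $m$ and $j$,
\[
\int_\Q\PP\bigl((j,x)\text{ is not good}\bigr)\,dx\le CN^{-2d-5/2}.
\]
\end{lem}

\begin{proof}
We have $\psi_{k-1,k}(y_{k-1})^1=\Xi-\zeta_k$ with $\Xi$ independent of $\zeta_k$. So for fixed $x$, ties have probability zero.

Take $j=0$ and $p\ge1$. The binomial coefficient $\binom{\mathcal N_\ell(k)}p$ counts the choices of $p$ times $i_1<\dots<i_p$ among the times $c_i$ counted by $\mathcal N_\ell(k)$. The scheme restarts from the boundary at each contact time, and contact at a given time is an open condition on $x$. Hence the Jacobians multiply, and almost everywhere
\[
1_{C^0_{0,k}}J_{0,k}^{1/2}\binom{\mathcal N_\ell(k)}p\le
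\sum_{0\le i_1<\dots<i_p<k}V^0_{0,i_1}V^\ell_{i_1,i_2}\cdots V^\ell_{i_p,k}1,
\]
where $V^0_{0,0}$ is the identity. By (R1) and (R2),
\[
\EE\int_\Q\sum_{k=1}^N1_{C^0_{0,k}}J_{0,k}^{1/2}\binom{\mathcal N_\ell(k)}p\,dx\le\bigl(1,(I+A_0)A_\ell^p1\bigr)_{\mathcal H}.
\]
This also holds for $p=0$. Multiply by $\eta_\ell^p$ and sum over $p$ and $\ell$. By Lemma~\ref{operator}, $\eta_\ell\|A_\ell\|\le1/2$ and $\|A_0\|\le\sqrt{3N}$. We get $\EE\int_\Q\mathcal Z_0\,dx\le CN^{3/2}$, and Markov's inequality completes the proof.
\end{proof}

The weight $J^{1/2}$ in $\mathcal Z$ might be very small. The next lemma, which is deterministic, shows that the Jacobian is itself controlled by the number of contacts.

\begin{lem}\label{sparse}
Suppose that $\|\varphi_{s,t}-\id\|_{C^2}\le M|t-s|^\beta$ for $s,t\in[0,T+1]$. There are $\tau_0\in(0,1]$ and $C$, depending only on $M,\beta,d$, such that for $0\le j\le TN$ the scheme started from $(j,x)$ has the following properties.
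\begin{enumerate}
\item[$(1)$] $|y_r-y_i|+\kappa_{i+1}+\dots+\kappa_r\le C((r-i)h)^\beta$ for $j\le i<r\le j+\tau_0N$.
\item[$(2)$] Let $\ell\le N$ be a power of two, and let $\mathsf n(\ell)$ be the number of blocks $(j+(i-1)\ell,j+i\ell]$, $i\ge1$, which contain a contact time not exceeding $j+\tau_0N$. If $(j,x)$ is good, then $\mathsf n(\ell)\le C\sqrt{N/\ell}\,\log N$.
\end{enumerate}
\end{lem}

\begin{proof}
We have $\|\psi_{i,r}-\id\|_{C^2}\le C(|r-i|h)^\beta$. Choose $\tau_0$ so that $[j,j+\tau_0N]$ is regular.

(1) If there is a contact time in $(i,r]$, let $k$ be the last one. Then $y_k^1=0$, and Lemma~\ref{geometry}\,(1) gives
\[
\tfrac12(\kappa_{i+1}+\dots+\kappa_r)\le\psi_{k,i}(y_k)^1\le C((r-i)h)^\beta.
\]
The bound on $y_r-y_i$ follows, because $|\psi_{r,i}(y_r)-y_i|\le\frac32(\kappa_{i+1}+\dots+\kappa_r)$.

(2) Let $c_1<\dots<c_p=k$ be the contact times in question. We may assume $p\ge1$. As there is no tie, the contact times do not change under small perturbations of $x$. Therefore
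\[
\log J_{j,k}(x)=\sum_{i=1}^p\Xi(c_{i-1},c_i),\qquad\Xi(i,r)=\log\det[D\psi_{i,r}(y_i)]',
\]
where $[\,\cdot\,]'$ denotes the lower right block of size $d-1$. Put $\Lambda=1+\log N+|\log J_{j,k}(x)|$, which is finite.

Since there is no tie, $\mathcal N_l(k)$ is the number of $i<p$ with $c_{i+1}-c_i>l$. Since $(j,x)$ is good, $\mathcal N_l(k)\le C\Lambda\sqrt{N/(l+1)}$ for $0\le l<N$. Choose one contact time $c$ in every second occupied block. The corresponding intervals $[c,c+\ell)$ are disjoint, so
\[
\tfrac12\mathsf n(\ell)\,\ell\le\ell+\sum_{i<p}\min(c_{i+1}-c_i,\ell)=\ell+\sum_{l<\ell}\mathcal N_l(k)\le C\Lambda\sqrt{N\ell}.
\]
Thus
\begin{equation}\label{blocks}
\mathsf n(\ell)\le\min\bigl(N/\ell,\ C\Lambda\sqrt{N/\ell}\bigr).
\end{equation}

It remains to bound $\Lambda$. Let $i<i'<r$. By (1) and the bound on $D^2\psi_{i',r}$,
\[
D\psi_{i,r}(y_i)=D\psi_{i',r}(y_{i'})\,D\psi_{i,i'}(y_i)+O\bigl(((r-i)h)^{2\beta}\bigr).
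\]
For any matrices, $[M_1M_2]'=[M_1]'[M_2]'+O(|M_1-I|\,|M_2-I|)$. Hence
\begin{equation}\label{defect}
|\Xi(i,r)-\Xi(i,i')-\Xi(i',r)|\le C((r-i)h)^{2\beta}.
\end{equation}
Let $\mathcal C_\ell$ consist of $c_0$ and of the first and last contact times in each occupied block of length $\ell$. Consider the sum of $\Xi$ over consecutive points of $\mathcal C_\ell$. For $\ell=N$ it is bounded by $C$, and for $\ell=1$ it equals $\log J_{j,k}(x)$. Passing from $\mathcal C_\ell$ to $\mathcal C_{\ell/2}$ inserts at most two points in each occupied block, between its first and last contact times. By (\ref{defect}), (\ref{blocks}) and (\ref{sum}) with $\beta$ in place of $\alpha$,
\[
|\log J_{j,k}(x)|\le C+C\sum_\ell\mathsf n(\ell)(\ell h)^{2\beta}\le C\Lambda^{2-4\beta}.
\]
So $\Lambda\le1+\log N+C\Lambda^{2-4\beta}$. Since $2-4\beta<1$, we get $\Lambda\le C\log N$, and (\ref{blocks}) gives the claim.
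\end{proof}

\begin{proof}[Proof of Theorem~$\ref{main theorem}$]
\emph{Step 1: good points are dense.} For $x_0\in\Q$, the set $B(x_0,h)\cap\Q$ has measure at least $ch^{d-1}$. By Lemma~\ref{good} and Markov's inequality, the probability that, for some $0\le j\le TN$, the points $x$ for which $(j,x)$ is not good have measure at least $ch^{d-1}$ is at most
\begin{equation}\label{bc}
CN^d\cdot N^{-2d-5/2}.
\end{equation}
This is summable in $m$. By the Borel--Cantelli lemma and Fubini's theorem, for almost every $\X$ we can choose the numbers $\zeta_k$, for each $m$, so that the following holds for all large $m$: for every $0\le j\le TN$, every point of $\Q$ is within distance $h$ of some $x$ with $(j,x)$ good. We fix an $\X$ which has this property in each of the finitely many charts. From now on, constants may depend on it.

\emph{Step 2: the estimate in a chart.} Choose $\tau\le\tau_0/2$ such that $\|D\varphi_{s,t}-I\|_\infty\le1/20$ for $|t-s|\le\tau$. Let $(Y,K)$ and $(\bar Y,\bar K)$ be solutions to the flat problem on $[s,t]$, driven by $\X$ and $\bar\X$. Suppose that $t-s\le\tau$ and that both stay in $\RR\times\Q$. Let $\ep>0$ be small with $\ep\ge|Y_s-\bar Y_s|+\varrho_\alpha(\X,\bar\X)$. We claim that
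\begin{equation}\label{chart}
\sup_{[s,t]}\bigl(|Y-\bar Y|+|K-\bar K|\bigr)\le C\ep^\theta .
\end{equation}

Choose $h=2^{-m}$ with $h^{\beta-\alpha}\le\ep<(2h)^{\beta-\alpha}$. Then $h^\alpha\le\ep$, because $\beta-\alpha<\alpha$. Until the first time $s'$ at which one of the solutions is on the boundary, we have $K=\bar K=0$ and $|Y-\bar Y|\le C\ep$, by (\ref{lagrange}) and Gronwall's inequality. If there is no such time, we are done. Otherwise let $a=jh$ be the first grid time not smaller than $s'$. By Lemma~\ref{apriori}, the distance remains at most $C\ep$ up to time $a\wedge t$. So assume $a<t$. By Step 1 there is a good $(j,x)$ such that $Y_a$ and $\bar Y_a$ are both within $C\ep$ of $(0,x)$.

We use the notation of Section 3 on $[a,t]$. Put $\bar W_r=\bar\varphi_{r,a}(\bar Y_r)$. Then $(\bar W,\bar K-\bar K_a,\bar Y^1)$ is an $(\ep,h)$-solution with constant $C$. Indeed, by (\ref{flow}), the functions $v$ and $\hat b$ of the two flows differ by at most $C\ep$. Moreover $e_r=(\bar\varphi_{a,r}-\varphi_{a,r})(\bar W_r)^1$ vanishes at $a$ and is $\alpha$-H\"older with constant $C\ep$. The same applies to $(Y,K)$.

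Now take the scheme started from $(j,x)$, and put $w_k=\varphi_{kh,a}(y_k+\zeta_ke_1)$. By (\ref{scheme}) and Lemma~\ref{sparse}\,(1),
\begin{equation}\label{step}
w_{k+1}-w_k=\kappa_{k+1}\bigl(v_{kh}(w_k)+O(h^\beta)\bigr).
\end{equation}
Let $\tilde W$ and $\tilde K$ be the linear interpolations of $w_k$ and $\kappa_{j+1}+\dots+\kappa_k$ at the times $kh$. They are $\beta$-H\"older with constant $C$, and $\|\tilde R\|_{[a,t]}\le Ch^\beta$. For $kh\le r\le(k+1)h$, we have $|\rho_r(\tilde W_r)-y^1_{k+1}|\le C_1h^\beta$ with some constant $C_1$. Put
\[
\tilde q_r=\bigl(\rho_r(\tilde W_r)-C_1h^\beta\bigr)^+ .
\]
Then $\tilde q$ vanishes wherever $\tilde K$ increases, and $|\tilde e|\le C_1h^\beta\le C_1\ep h^\alpha$. Thus $(\tilde W,\tilde K,\tilde q)$ is an $(\ep,h)$-solution. By Lemma~\ref{sparse}\,(2), it is $\Lambda$-sparse with $\Lambda=C\log N\le C\log(1/\ep)$.

Apply Proposition~\ref{stability} to compare each of the two solutions with the scheme. Since $2-4\alpha<1$, the factor $\exp(C\Lambda^{2-4\alpha}\log\Lambda)$ is at most $C\ep^{\theta-1}$. Returning to $Y$ and $\bar Y$ by (\ref{flow}), we obtain (\ref{chart}).

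\emph{Step 3: the domain $D$.} By Lemma~\ref{apriori}, we can decrease $\tau$ so that all solutions under consideration move by at most $r_0$ in time $\tau$. Two solutions at distance at most $r_0$ then stay for a time $\tau$ in the same ball $B(y,3r_0)$. If this ball lies in a chart, (\ref{chart}) applies. If it lies in $D$, there is no reflection, and (\ref{chart}) holds with $\theta=1$ by Gronwall's inequality. We iterate at most $k=\lceil T/\tau\rceil$ times and obtain the bound $C\ep^{\theta^k}$ on $[s,T]$ for all small $\ep$. For larger $\ep$ this bound is trivial by Lemma~\ref{apriori}. Since $k$ does not depend on $\theta$ and $\theta<1$ is arbitrary, (\ref{continuity}) follows. Taking $\bar\X=\X$ and $\bar Y_s=Y_s$ gives uniqueness, and existence is Lemma~\ref{apriori}\,(2).
\end{proof}

\section{Reflected differential equations driven by fractional Brownian motion}

Let $(B_t)_{t\in\RR}$ be an $n$-dimensional fractional Brownian motion with Hurst parameter $1/4<H\le1/2$. Let $B^m$ be its linear interpolation on the grid $2^{-m}\mathbb Z$. For each $\beta\in(1/4,H)$, the lifts $\B^m$ converge almost surely, in $\varrho_\beta$ on compact intervals, to the canonical rough path $\B$; see \cite{coutin-qian} and \cite[Chapter 15]{fv}.

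\begin{thm}\label{fbm theorem}
Let $1/4<\alpha<H\le1/2$ and assume {\rm (S)}. Let $\sigma$ be any smooth coefficient. Suppose that $b=\sigma u$ near $\partial D$ for some smooth $\RR^n$-valued function $u$; for example, $b=0$. Then statements $(1)$ and $(2)$ of Theorem~$\ref{main theorem}$ hold almost surely for $\X=\B$.

In particular, the solution is adapted to $B$ and has the semiflow property. Almost surely, the solutions driven by $B^m$ converge to it, uniformly in time and in the starting point.
\end{thm}

The next lemma is a concrete form of the reflection positivity established in \cite{jno}.

\begin{lem}\label{fbm reversible}
The rough path $\B$ can be realized so that it is reversible.
\end{lem}

\begin{proof}
Since $\B$ is the limit of the dyadic interpolations, the lift commutes with dyadic shifts and with time reversal. Moreover, $\B_{0,t}$ is a function of the increments of $B$ between $0$ and $t$. It is therefore enough to check (R1) and (R2) for the increments of one component of $B$. For $H=1/2$, take $U$ constant.

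For $H<1/2$, let $\mu(d\lambda)=H\,\Gamma(1-2H)^{-1}\lambda^{-1-2H}d\lambda$ on $(0,\infty)$, so that
\[
2\int_0^\infty(1-e^{-\lambda t})\,\mu(d\lambda)=t^{2H},\qquad t\ge0.
\]
Let $U_t(f)$, where $t\in\RR$ and $f\in L^2(\mu)$, be a centered Gaussian family with
\[
\EE[U_s(f)U_t(\tilde f)]=\int e^{-\lambda|t-s|}f(\lambda)\tilde f(\lambda)\,\mu(d\lambda).
\]
Using an orthonormal basis of $L^2(\mu)$, we regard $U_t$ as an element of $\RR^{\mathbb N}$. The law of $U$ is invariant under shifts and under time reversal. For $s\le0\le t$, the variable $U_t(f)-U_0(e^{-\lambda t}f)$ is orthogonal to every $U_s(\tilde f)$. Hence the past and the future of $U$ are independent given $U_0$. The $L^2$-limit
\[
B_t=\lim_{\delta\downarrow0}\,(U_t-U_0)\bigl(1_{(\delta,\infty)}\bigr)
\]
exists and satisfies $\EE[B_{s,t}^2]=|t-s|^{2H}$, so it is a fractional Brownian motion. Its increment $B_{s,t}$ is a fixed antisymmetric function of $(U_s,U_t)$, and (R1), (R2) follow.
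\end{proof}

\begin{proof}[Proof of Theorem~$\ref{fbm theorem}$]
Fix $\beta\in(\alpha,H)$. If $u=0$, the first assertion follows from Theorem~\ref{main theorem} and Lemma~\ref{fbm reversible}. In general we work in a chart, where $b=\sigma u$ and $u$ is bounded and Lipschitz, and we put the drift into the signal.

For a Lipschitz path $g$, let $T_g\B$ be the translated rough path. Its flow is that of the equation $dy=\sigma(y)(d\B+\dot g\,dt)$. Given $(j,x)$ with $0\le j\le TN$, define $g=g^{j,x}$ by $g_0=0$ and
\[
\dot g=u(y_k)\ \text{ on }(kh,(k+1)h)\ \text{ for }j\le k<j+N,\qquad\dot g=0\ \text{ elsewhere},
\]
where $(y_k)$ is the scheme (\ref{scheme}) started from $(j,x)$ for $T_g\B$. This is a recursive definition, because $y_k$ depends on $g$ only up to time $kh$. Given $(\zeta_k)$, the path $g$ is adapted to $B$, and $|\dot g|\le\|u\|_\infty$.

We use Girsanov's theorem for fractional Brownian motion \cite[Theorem 2]{no}. Let $\mathsf W$ be the Wiener process in the Volterra representation of $B$ on $[0,T+1]$. For $H<1/2$, put
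\[
\vartheta_s=c_H\,s^{H-1/2}\int_0^s(s-r)^{-1/2-H}r^{1/2-H}\dot g_r\,dr
\]
with the appropriate normalizing constant $c_H$, and for $H=1/2$ put $\vartheta=\dot g$. The process $\vartheta$ is adapted and bounded by a deterministic constant. Hence $B+g$ is a fractional Brownian motion under the measure
\[
d\tilde\PP=\exp\Bigl(-\int(\vartheta,d\mathsf W)-\frac12\int|\vartheta|^2ds\Bigr)d\PP,
\]
and $\|d\PP/d\tilde\PP\|_{L^2(\tilde\PP)}\le C$. Since $g$ is piecewise linear on a dyadic grid, the canonical lift of $B+g$ is $T_g\B$. By the Cauchy--Schwarz inequality,
\[
\PP\bigl((j,x)\text{ is not good for }T_g\B\bigr)\le C\,\PP\bigl((j,x)\text{ is not good for }\B\bigr)^{1/2}.
\]
By Lemma~\ref{good}, the integral of the left side over $\Q$ is at most $CN^{-d-5/4}$. So the bound (\ref{bc}) becomes $CN^{-5/4}$. This is still summable, and Step 1 of the proof of Theorem~\ref{main theorem} holds for the new scheme.

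For a fixed path, the $\beta$-H\"older norms of $T_g\B$ are bounded uniformly in $m,j,x$. Hence Lemma~\ref{sparse} applies with uniform constants. In Step 2, we define $w_k$ as before, using the flow $\varphi$ of $\B$. By (\ref{lagrange}) and $b=\sigma u$, the identity (\ref{step}) becomes
\[
w_{k+1}-w_k=\kappa_{k+1}\bigl(v_{kh}(w_k)+O(h^\beta)\bigr)+h\bigl(\hat b_{kh}(w_k)+O(h^\beta)\bigr).
\]
Thus the interpolated scheme is again a sparse $(\ep,h)$-solution. The rest of Steps 2 and 3 is unchanged.

The convergence of the solutions driven by $B^m$ follows from (\ref{continuity}). It shows that $Y_t$ is a function of $(B_r)_{0\le r\le t}$ for dyadic $t$, and hence for all $t$ by continuity. The semiflow property follows from uniqueness.
\end{proof}

\begin{rem}
If $\sigma\sigma^{\top}$ is invertible on $\partial D$, every smooth drift is allowed: take $u=\sigma^{\top}(\sigma\sigma^{\top})^{-1}b$. In the counterexample of \cite{gassiat}, $\sigma$ vanishes at a boundary point where $b$ points outward, so that $b$ is not in the range of $\sigma$.
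\end{rem}

\section{Dependence of the exceptional set on the coefficient}

In Theorem~\ref{fbm theorem}, the coefficient is fixed before the path is drawn. We show that this order cannot be changed. In particular, no almost sure property of the path alone implies the theorem.

\begin{thm}\label{counterexample}
Let $1/4<H<1/2$, $nH>2$ and $d=n+2$. Let $D=\HH$, $\gamma=e_1$ and $b=0$. For almost every path of $B$, there is a smooth, compactly supported $\sigma$ such that $(\ref{rrde})$ with $\X=\B$ has two different solutions on $[0,1]$ starting at the origin.
\end{thm}

The hyperbolic mechanism in the proof is Gassiat's \cite{gassiat}. We replace his drift by a smooth function of $B$.

\begin{proof}
Put $\lambda=B^1$, choose $0<p<\frac1{2H}-1$, and let
\[
t_k=k^{-p},\quad s_k=t_k-k^{-8},\quad\delta_k=\lambda_{t_k}-\min_{[t_{k+1},t_k]}\lambda,\quad r_k=\prod_{j<k}(\cosh\delta_j)^{-1}.
\]
For large $k$, we have $t_{k+1}<s_k$, and the oscillation of $\lambda$ on $[s_k,t_k]$ is $O(k^{-2})$. We first show that almost surely, for large $k$,
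\begin{equation}\label{two facts}
r_k\le\exp(-ck^{a}),\qquad{\rm dist}\bigl(B([0,s_k]),B([t_k,1])\bigr)\ge k^{-C},
\end{equation}
where $a=1-2H(1+p)>0$.

Let $X_j=\lambda_{t_{j+1},t_j}$ and $S_k=\sum_{j<k}(X_j^+)^2$. Then $\EE S_k$ is of order $k^a$. The covariance matrix of $(X_j)_{j<k}$ has non-positive off-diagonal entries, non-negative row sums and diagonal entries at most $1$. So its norm is at most $2$, and the Gaussian Poincar\'e inequality gives ${\rm Var}\,S_k\le8\,\EE S_k$. Chebyshev's inequality and the Borel--Cantelli lemma along $k=2^i$ give $S_k\ge ck^a$ for large $k$. Since $\delta_j\ge X_j^+$, the first bound follows.

For the second bound, choose $\alpha<H$ with $n\alpha>2$, and take grids of mesh $\eta=k^{-q}$ in the two intervals. The probability that $|B_{s,t}|\le2\eta^\alpha$ for some pair of grid points, one in each interval, is at most $C\eta^{-2}(\eta^\alpha k^{8H})^n$. This is summable if $q$ is large. As $B$ is H\"older with an exponent greater than $\alpha$, the distance is at least $\eta^\alpha$ for large $k$.

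Fix such a path. By (\ref{two facts}), there are smooth functions $\phi_k:\RR^n\to[0,1]$ which equal $0$ on $B([0,s_k])$ and $1$ on $B([t_k,1])$, with $\|\phi_k\|_{C^l}\le C_lk^{Cl}$ for every $l$. Hence, for large $k_0$, the function
\[
\Psi=10\sum_{k\ge k_0}r_k\,\phi_k\,e^{-\lambda_{t_k}A}e_1,\qquad A=\begin{pmatrix}0&1\\1&0\end{pmatrix},
\]
from $\RR^n$ to $\RR^2$ is smooth. Write $y=(z,\xi)\in\RR^2\times\RR^n$. Let the $i$-th column of $\sigma$ be the image of $\partial/\partial\xi^i$ under the diffeomorphism $(w,\xi)\mapsto(e^{\xi^1A}(w-\Psi(\xi)),\xi)$. We cut $\sigma$ off outside a large ball, which the trajectories below do not leave. For solutions with $\xi_t=B_t$, equation (\ref{lagrange}) reads
\begin{equation}\label{explicit}
z_t=e^{\lambda_{s,t}A}z_s-e^{\lambda_tA}\bigl(\Psi(B_t)-\Psi(B_s)\bigr)+\int_s^te^{\lambda_{r,t}A}e_1\,dK_r .
\end{equation}

Put $c_k=z^2_{t_k}/r_k$. Let $k\ge k_0$, and suppose that $c_{k+1}\in[1,4]$ and $0\le z^1_{t_{k+1}}\le C_1(k+1)^{-2}r_{k+1}$, where $C_1$ is chosen below. We continue the solution up to time $t_k$.

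Write $z_{t_{k+1}}=R(\sinh\mu,\cosh\mu)$. Then $\mu=O(k^{-2})$ and $R=r_{k+1}(c_{k+1}+O(k^{-2}))$. On $[t_{k+1},s_k]$, the path $\Psi(B_t)$ is constant. Let $\mu_t$ be the one-dimensional Skorohod reflection of $\mu+\lambda_{t_{k+1},t}$. Then $z_t=R(\sinh\mu_t,\cosh\mu_t)$ solves (\ref{explicit}), with $K$ equal to $R$ times the reflection term of $\mu_t$. Since $\mu_{s_k}=\delta_k+O(k^{-2})$, we get
\[
z^2_{s_k}=r_k\bigl(c_{k+1}+O(k^{-2})\bigr),\qquad0\le z^1_{s_k}\le z^2_{s_k}\le5r_k .
\]
On $[s_k,t_k]$ we take any solution given by Lemma~\ref{apriori}. By (\ref{explicit}),
\[
z_t=z_{s_k}+\bigl(K_{s_k,t}-10r_k\phi_k(B_t)\bigr)e_1+O\bigl(k^{-2}(r_k+K_{s_k,t})\bigr).
\]
Evaluating this at the last time on the boundary gives $K_{s_k,t_k}\le10r_k-z^1_{s_k}+O(k^{-2}r_k)$. This bound is trivial if there is no such time. As $\phi_k(B_{t_k})=1$, it follows that
\[
0\le z^1_{t_k}\le C_1k^{-2}r_k,\qquad c_k=c_{k+1}+O(k^{-2}).
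\]
Here $C_1$ depends only on the path, because the estimate on $[s_k,t_k]$ used only the bound $0\le z^1_{s_k}\le z^2_{s_k}\le 5r_k$.

Take $k_0$ so large that the errors $c_k-c_{k+1}$ add up to at most $1/4$ in absolute value. For $c\in\{2,3\}$ and $l>k_0$, start at time $t_l$ from $z=(0,cr_l)$ and $\xi=B_{t_l}$. By induction we obtain a solution on $[t_l,t_{k_0}]$ with $|c_{k_0}-c|\le1/4$. Let $l\to\infty$. By Lemma~\ref{apriori}\,(1), a subsequence converges to a solution on $[0,t_{k_0}]$ which starts at the origin and satisfies the same inequality. The solutions for $c=2$ and $c=3$ are therefore different, and both extend to $[0,1]$ by Lemma~\ref{apriori}\,(2).
\end{proof}

\begin{rem}
For large $k_0$, the two solutions stay close to the origin up to time $t_{k_0}$. So $\HH$ can be replaced by any bounded smooth domain which coincides with $\HH$ near the origin.
\end{rem}

\end{document}
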